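\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Var}{Var}
\title{Infinitely many steps of replica symmetry breaking\\ in the Ising spin glass on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the $\pm J$ spin glass on a random regular graph needs infinitely many steps of replica symmetry breaking: the optimal $r$-step M\'ezard--Parisi bound decreases strictly with $r$, so that no finite-step solution gives the free energy. For every connectivity $c\ge3$, this holds in an interval of temperatures below the critical temperature $T_c$, in zero or weak uniform field. For all large $c$, odd or even, the interval reaches temperatures of order $T_c/\sqrt c$. For even $c$ and for $c=3$ it contains every positive temperature below $T_c$. The proof splits the last step of a supposedly optimal solution by a random erasure.
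\end{abstract}

\section{Introduction}

Parisi's solution of the Sherrington--Kirkpatrick (SK) model is the limit of a sequence of approximations, indexed by the number $r$ of steps of replica symmetry breaking (RSB) \cite{Par}. Guerra and Talagrand proved that the limit is the free energy \cite{Gue,Tal}. Whether the limit is needed is a separate question. In a given model there are three possibilities.
\begin{itemize}
\item The replica symmetric approximation, $r=0$, is already optimal.
\item The approximations improve for finitely many steps and then stop improving.
\item No finite number of steps is optimal. This is the meaning of \emph{full RSB} in this paper.
\end{itemize}
For the SK model, the third possibility was established by Auffinger, Chen and Zeng at zero temperature \cite{ACZ}, by Zhou near the critical point \cite{Zhou}, and by Lopatto in the whole glassy phase \cite{Lop1,Lop2}.

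Less is known on random regular graphs. Thouless studied the transition on the Bethe lattice \cite{Tho}, and Mottishaw predicted RSB below it by a replica expansion \cite{Mot}. M\'ezard and Parisi constructed the one-step solution \cite{MP}. The $r$-step functionals are rigorous bounds \cite{FLT,LO}, and an exact variational formula over a larger, non-hierarchical class was obtained in \cite{CP}.

Following a suggestion of Parisi \cite{Par2}, Concetti constructed a full-RSB functional for this model, derived its self-consistency equations, and conjectured that it is exact \cite{Con1}. He later proved that, with a general Parisi parameter, it is at least as good as every finite-step bound. He left open whether some finite-step bound is already exact \cite{Con2}. For graphs with Poisson degrees, the infimum over all $r$ has recently been shown to give the free energy \cite{Pan,OAI}. These results do not decide whether a finite $r$ suffices.

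In this paper we show that a finite $r$ does not suffice, in a range of temperatures that is nonempty for every connectivity. In that range the full-RSB bound is strictly better than every finite-step bound.

We suppose that a finite-step solution is optimal and insert a new level just before its last one. At the new level each cavity field is revealed with probability $p$. Optimality then constrains the conditional mutual information $I(p)$ of two cavity fields: neither $I(0)$ nor $I(1)$ can exceed the average of $I$. For even connectivity and zero field, a reflection argument shows that $I$ is strictly convex, a contradiction. An odd connectivity or a uniform field destroys the reflection symmetry. We treat these cases by estimates that are uniform in the number of steps, in the Parisi parameters, and in the size of the last step.

Several ingredients have precedents. A perturbation at the end of the hierarchy is used in \cite{ACZ}. Gaps in the SK Parisi measure are excluded by a shape argument of the same kind in \cite{Lop1,Lop2,Pei}, and the polynomial $C_4$ of Lemma~\ref{expansion} is familiar from that setting. The constraints at $p=0$ and $p=1$ correspond to the two types of instability of one-step solutions \cite{MR,RBMM}. Interpolation by erasures comes from coding theory \cite{MMU}. Lemma~\ref{kernel} is a hierarchical version of known facts on hyperbolic kernels \cite{FH,MPy}, and is close to the expansion behind the interpolation bounds \cite{PT}. A related convexity property for Gaussian cavity fields appears in \cite{CIM}.

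Section 2 defines the model and states the results. Section 3 derives the constraints on an optimal finite-step solution, and Section 4 shows that they cannot be met. An explicit Fourier inequality is proved in the appendix.

\section{The model}

Take a random $c$-regular graph on $N$ vertices, $c\ge 3$, from the configuration model. Let the couplings $J_{ij}$ be independent uniform signs. For $\beta>0$ and $B\in\mathbb R$ put
\[
\Pi_N=\frac1N\,\E\log\sum_{\sigma\in\{-1,1\}^N}\exp\Big(\beta\sum_{\langle ij\rangle}J_{ij}\sigma_i\sigma_j+B\sum_i\sigma_i\Big).
\]
This is $-\beta$ times the free energy density. We write $\theta=\tanh\beta$ and define $\beta_c$ by $(c-1)\tanh^2\beta_c=1$.

Fix $r\ge0$. Let $\cM_r=[-1,1]$, and let $\cM_{j-1}$ be the compact space of probability measures on $\cM_j$. An $r$-step \emph{order parameter} is a probability measure $\mu$ on $\cM_0$ that is invariant under the flip induced by $t\mapsto-t$. It generates a \emph{path} $(A_0,\dots,A_r)$: the root $A_0$ is drawn from $\mu$, and each $A_j$ is drawn from $A_{j-1}$. The endpoint $t=A_r$ is a cavity magnetization. The field it exerts on a neighbour is $u=\operatorname{artanh}(\theta t)\in[-\beta,\beta]$.

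Take several independent paths, which we also call \emph{legs}, and let $\cF_j$ be generated by their levels $0,\dots,j$. Given $0=x_0\le x_1\le\dots\le x_r\le1$ and a bounded function $F$ of the endpoints, define
\begin{equation}\label{rec}
F_r=F,\qquad F_{j-1}=\frac1{x_j}\log\E\big[e^{x_jF_j}\,\big|\,\cF_{j-1}\big],
\end{equation}
with a plain conditional expectation when $x_j=0$. The vertex and edge functions are
\[
F^{(n)}=\log\cosh\Big(B+\sum_{i=1}^nu_i\Big)-\sum_{i=1}^n\log\cosh u_i,\qquad F^{(\mathrm e)}=\log(1+\theta t_1t_2).
\]
The contributions $\Phi^{(\mathrm v)}=\E F^{(c)}_0$ and $\Phi^{(\mathrm e)}=\E F^{(\mathrm e)}_0$ are symmetric multilinear forms in the order parameters of the legs. The M\'ezard--Parisi functional and the $r$-step bound are
\[
\Phi(x,\mu)=\log2+\frac c2\log\cosh\beta+\Phi^{(\mathrm v)}(\mu,\dots,\mu)-\frac c2\Phi^{(\mathrm e)}(\mu,\mu),\qquad
\Phi_r=\inf_{x,\mu}\Phi(x,\mu).
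\]
The couplings do not appear because their only effect is to symmetrize $\mu$. For the same reason, flip invariance is no restriction. We have $\Phi_{r+1}\le\Phi_r$, and \cite[Theorem 3]{LO} gives
\begin{equation}\label{upper}
\limsup_{N\to\infty}\Pi_N\le\Phi_\infty:=\inf_r\Phi_r .
\end{equation}

\begin{theorem}\label{main}
There are an absolute constant $\beta_0>0$ and numbers $\varepsilon_c>0$, $B_0(c,\beta)>0$ such that
\[
\Phi_r<\Phi_0\quad\Longrightarrow\quad\Phi_{r+1}<\Phi_r\qquad\text{for every }r,
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $c\ge4$, $\beta\le\beta_0$ and $|B|\le\beta_0$;
\item[(ii)] $c\ge4$, $|\beta-\beta_c|\le\varepsilon_c$ and $|B|\le\varepsilon_c$;
\item[(iii)] $c\ge4$ is even, $\beta$ is arbitrary and $|B|\le B_0(c,\beta)$;
\item[(iv)] $c=3$, and $\beta$ and $B$ are arbitrary.
\end{enumerate}
\end{theorem}

In these regions the variational problem is therefore either replica symmetric or full RSB. Below the critical temperature, in a weak field, it is the latter.

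\begin{theorem}\label{full}
For every $c\ge3$ there is $\beta_1(c)\in(\beta_c,\infty]$ with the following property. If $\beta_c<\beta<\beta_1(c)$ and $|B|$ is small enough, depending on $c$ and $\beta$, then
\[
\Phi_0>\Phi_1>\Phi_2>\dots>\Phi_\infty\ge\limsup_{N\to\infty}\Pi_N .
\]
One can take $\beta_1(c)\ge\beta_0$ for all $c$, and $\beta_1(c)=\infty$ if $c$ is even or $c=3$.
\end{theorem}

Since $\beta_c\sim c^{-1/2}$, the ratio $\beta_0/\beta_c$ grows like $\sqrt c$.

\section{The finite replica symmetry breaking problem}

The first subsection collects properties of the recursion \eqref{rec}. The second shows that minimizers solve the self-consistency equation. The third derives a necessary condition for the hierarchy to stop.

\subsection{Tilted measures and positive kernels}

The \emph{tilt} by $F$ is the measure $\PP^F$ with density
\[
\prod_{j=1}^re^{x_j(F_j-F_{j-1})}=W_F\,e^{x_rF},\qquad W_F=\exp\Big(-\sum_{j=0}^{r-1}(x_{j+1}-x_j)F_j\Big).
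\]
The $j$-th factor is the conditional density of level $j$. The law of the roots is unchanged. The following facts hold by backward induction in \eqref{rec}.
\begin{enumerate}
\item[(T1)] $\E[F|\cF_j]\le F_j\le\log\E[e^F|\cF_j]$. Moreover $|F_j-G_j|$ and $|\log W_F-\log W_G|$ are at most $\|F-G\|_\infty$.
\item[(T2)] $(F+G)_j-F_j$ is the recursion of $G$ under $\PP^F$. So tilting by $F+G$ is tilting by $F$ and then by $G$. If $F$ is a sum of functions of disjoint groups of legs, the recursion is additive and the groups remain independent under $\PP^F$.
\item[(T3)] Let $\tau\in[-1,1]$ be a function of a group of legs, possibly tilted. Put $\tilde A_r=\tau$, and let $\tilde A_{j-1}$ be the conditional law of $\tilde A_j$ given $\cF_{j-1}$. This defines a path, the \emph{path of $\tau$}. It can replace the group in any recursion with other independent legs that involves the group only through $\tau$.
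\item[(T4)] If $x_j>0$, then $\partial\,\E F_0/\partial x_j=x_j^{-1}\E^F[F_j-F_{j-1}]$.
\end{enumerate}

\begin{lemma}\label{kernel}
Let $0<x_1<\dots<x_r<x_{r+1}:=1$ and $0<\vartheta\le1$. Restrict the endpoints to a compact interval on which $\vartheta t^2<1$. For two paths put $G=\log(1-\vartheta tt')$. There are continuous injective maps $\varphi_j$ from $\cM_j$ into the open unit ball of a Hilbert space such that
\[
e^{x_{j+1}G_j}=1-\langle\varphi_j(A_j),\varphi_j(A'_j)\rangle,\qquad 0\le j\le r .
\]
For $j<r$, the map $\varphi_j$ is linear in the measure $A_j$.
\end{lemma}

\begin{proof}
Take $\varphi_r(t)=\sqrt\vartheta\,t$. Given $\varphi_j$, write $(1-z)^{x_j/x_{j+1}}=1-\sum_{n\ge1}b_nz^n$. All $b_n$ are positive and their sum is $1$. The map
\[
\varphi_{j-1}(A)=\bigoplus_{n\ge1}\sqrt{b_n}\int\varphi_j^{\otimes n}\,dA
\]
is continuous, has norm less than $1$, and satisfies the identity. By the Stone--Weierstrass theorem, a finite signed measure on $\cM_j$ is determined by its integrals of $\varphi_j^{\otimes n}$, $n\ge0$. Hence $\varphi_{j-1}$ is injective.
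\end{proof}

For $s>0$, it follows that $e^{-sG_j}$ is a power series in $\langle\varphi_j,\varphi_j'\rangle$ with constant term $1$ and positive coefficients. In particular $W_G$ is a positive semidefinite kernel in the two paths.

\subsection{The self-consistency equation}

With $\tau_n=\tanh(B+u_1+\dots+u_n)$ we have
\begin{equation}\label{add}
F^{(n+1)}=F^{(n)}+\log(1+\theta\,\tau_n t_{n+1}).
\end{equation}
Take $c-1$ legs with order parameter $\mu$ and tilt them by $F^{(c-1)}$. Let $T\mu$ be the symmetrized law of the root of the path of $\tau_{c-1}$. By \eqref{add}, (T2) and (T3), the difference
\begin{equation}\label{cav}
\Phi^{(\mathrm v)}(\mu,\dots,\mu,\nu)-\Phi^{(\mathrm e)}(T\mu,\nu)
\end{equation}
does not depend on the order parameter $\nu$.

\begin{lemma}\label{fixed}
The infimum $\Phi_r$ is attained. If $(x,\mu)$ is a minimizer, and either $r=0$ or $0<x_1<\dots<x_r<1$, then $T\mu=\mu$.
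\end{lemma}

\begin{proof}
The functional is continuous on a compact set. Put $\alpha=T\mu-\mu$. By \eqref{cav}, the derivative of $\Phi(x,\mu+s\alpha)$ at $s=0$ is $c\,\Phi^{(\mathrm e)}(\alpha,\alpha)$, and it must be nonnegative. By flip invariance we may replace $F^{(\mathrm e)}$ with $\log(1-\theta tt')$. Lemma~\ref{kernel} gives
\[
\Phi^{(\mathrm e)}(\alpha,\alpha)=-\frac1{x_1}\sum_{n\ge1}\frac1n\Big\|\int\varphi_0^{\otimes n}d\alpha\Big\|^2,
\]
where $x_1=1$ if $r=0$. All the integrals therefore vanish, and $\alpha=0$.
\end{proof}

Call an $r$-step pair $(x,\mu)$ \emph{terminal} if $r\ge1$, $0<x_1<\dots<x_r<1$, the measure $A_{r-1}$ is not almost surely a point mass, and $\Phi(x,\mu)=\Phi_{r+1}$.

Suppose that $\Phi_{r+1}=\Phi_r<\Phi_0$ for some $r$, and take the least such $r$. Then $\Phi_{r-1}>\Phi_r$, and every $r$-step minimizer is terminal. Indeed, in each degenerate case one level can be removed without changing the value:
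\begin{itemize}
\item if $x_{j-1}=x_j$, including $x_1=0$, two levels merge;
\item if $x_r=1$, then $t$ can be replaced by $\E[t|\cF_{r-1}]$, because $e^{F^{(c)}}$ and $e^{F^{(\mathrm e)}}$ are affine in each $t_i$;
\item if $A_{r-1}$ is almost surely a point mass, the last level is trivial.
\end{itemize}
To prove Theorem~\ref{main}, it is thus enough to show that no terminal pair exists. Until the end of Section~\ref{critical} we fix a terminal pair and write $m=x_r$. It minimizes the $r$-step functional, so $T\mu=\mu$. No constant below depends on $r$, $x$ or $\mu$.

\subsection{Splitting the last step}

A \emph{refinement} of $\mu$ is an $(r+1)$-step order parameter $\xi$ that becomes $\mu$ when its last two levels are merged, that is, when $A_{r-1}$ is replaced by its barycentre. We use it with the parameters $(x_1,\dots,x_{r-1},m,m)$. Its value is then $\Phi(x,\mu)=\Phi_{r+1}$. Refinements form a convex set. The map $T$ commutes with merging, so it sends refinements to refinements.

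Let $\cV$ and $\cE$ be the multilinear forms $m\,\E^F[F_r-F_{r-1}]$ on refinements, for $F=F^{(c)}$ and $F=F^{(\mathrm e)}$ respectively. Here $r$ indexes the new level. Lowering the $r$-th parameter slightly cannot lower the value below $\Phi_{r+1}$. Hence (T4) gives
\begin{equation}\label{U}
U(\xi):=\cV(\xi,\dots,\xi)-\frac c2\,\cE(\xi,\xi)\le0\qquad\text{for every refinement }\xi.
\end{equation}
If $\alpha$ is a difference of two refinements, then
\begin{equation}\label{dU}
\cV(\xi,\dots,\xi,\alpha)=\cE(T\xi,\alpha).
\end{equation}
To see this, use \eqref{add} and (T2) to write
\[
\cV(\xi,\dots,\xi,\xi')=\cE(T\xi,\xi')+m\,\E^{F^{(c)}}\big[F^{(c-1)}_r-F^{(c-1)}_{r-1}\big].
\]
In the last term, leg $c$ enters only through the density of the tilt. This density is a function of the merged paths, so the term does not depend on $\xi'$.

There are two extreme refinements. In $\xi_0$ the new level reveals nothing about $t$, and in $\xi_1$ it reveals $t$. The map $T$ preserves each of these properties, so $T\xi_0=\xi_0$ and $T\xi_1=\xi_1$. Put $\xi_p=(1-p)\xi_0+p\,\xi_1$. Clearly $U(\xi_0)=0$. Also $U(\xi_1)=m^2\,\partial\Phi(x,\mu)/\partial x_r=0$, because $x_r$ is an interior minimizer. Together with \eqref{dU}, this shows that
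\begin{equation}\label{double}
\text{the polynomial $p\mapsto U(\xi_p)$ and its derivative vanish at $p=0$ and $p=1$.}
\end{equation}

We now compute this polynomial. Tilt each leg of $\mu$ by $-\log\cosh u_i$, and denote the resulting expectation by $\hE$. The legs are still independent, identically distributed and flip invariant. Let $P_i$ be the conditional law of $u_i$ given $\cF_{r-1}$ under this tilt, with mean $\bar u_i$ and variance $v_i$. Put
\[
\Delta=\hE v_i>0,\qquad W=W_{\log\cosh(B+\sum_iu_i)},
\]
where $W$ is computed under $\hE$. For probability measures $Q_1,\dots,Q_c$ define
\[
Z=\int\cosh^m\Big(B+\sum_iz_i\Big)\prod_iQ_i(dz_i),\qquad f=Z\log Z,
\]
and the difference operators
\[
D_if=\int f|_{Q_i=\delta_u}\,P_i(du)-f|_{Q_i=P_i}.
\]
The operator $D_i$ annihilates functions that are affine in $Q_i$. Under $\hE_p$ we take, independently for each leg, $Q_i=\delta_{u_i}$ with probability $p$ and $Q_i=P_i$ otherwise. Define
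\begin{equation}\label{I}
I(p)=\hE_p[W\,D_1D_2f].
\end{equation}
Since $W$ is $\cF_{r-1}$-measurable, each derivative in $p$ applies a difference operator to one more leg:
\begin{equation}\label{Ik}
I^{(k)}(p)=(c-2)(c-3)\cdots(c-k-1)\;\hE_p[W\,D_1\cdots D_{k+2}f].
\end{equation}

\begin{proposition}\label{criterion}
A terminal pair satisfies $\max\{I(0),I(1)\}\le\int_0^1I(p)\,dp$. In particular, $I$ is not strictly convex on $[0,1]$.
\end{proposition}

\begin{proof}
For $\xi_p$, the quantity $m(F^{(c)}_r-F^{(c)}_{r-1})$ is the logarithm of the conditional density of the revealed fields. By (T2) it equals $\log Z-\log Z(P_1,\dots,P_c)$ plus one term for each revealed leg, depending on that leg alone. Therefore $\cV(\xi_p,\dots,\xi_p)$ equals $\hE_p[Wf]$ plus an affine function of $p$. Since $\cE(\xi_p,\xi_p)$ is quadratic,
\[
\frac{d^2}{dp^2}U(\xi_p)=c(c-1)\big(I(p)-\text{const}\big).
\]
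By \eqref{double} the left side has integral zero. By \eqref{U} and \eqref{double} it is nonpositive at both endpoints.
\end{proof}

With the law of the legs held fixed, definition \eqref{I} makes sense for any number $n\ge2$ of legs and any field $B'$. We denote that polynomial by $I_{n,B'}$, so that $I=I_{c,B}$.

\section{The full replica symmetry breaking}

We first treat connectivity three and even connectivity. We then derive an expansion of the differences, and use it at weak coupling and near the critical point. The last subsection excludes replica symmetry and proves Theorem~\ref{full}.

\subsection{Connectivity three}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
The polynomial $U(\xi_p)$ has degree at most $3$, so by \eqref{double} it vanishes identically. Put $\xi=\xi_{1/2}$ and $\alpha=T\xi-\xi$. By \eqref{dU}, the derivative of $U(\xi+s\alpha)$ at $s=0$ is $3\cE(\alpha,\alpha)$. Hence \eqref{U} gives $\cE(\alpha,\alpha)\le0$.

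For a refined path, let $Q$ be the measure on $[-1,1]$ drawn at the new level, and let $P$ be its conditional mean given $\cF_{r-1}$. Apply Lemma~\ref{kernel} to the merged paths, with $\vartheta=\theta$. Write $\varphi=\varphi_{r-1}$ and $X=\langle\varphi(Q),\varphi(Q')\rangle$. Then
\[
\cE=\E\big[W_G\,(1-X)\big(\log(1-X)-mG_{r-1}\big)\big].
\]
We expand using
\begin{equation}\label{series}
(1-X)\log(1-X)=-X+\sum_{n\ge2}\frac{X^n}{n(n-1)}.
\end{equation}
The terms affine in $X$ have conditional expectations that depend only on the merged paths, so $\alpha$ annihilates them. Moreover, $W_G$ is the product of $(1-\langle\varphi(P),\varphi(P')\rangle)^{-s}$, where $s=1-x_{r-1}/m>0$, and of $1$ plus a positive semidefinite kernel. Thus, for some $b_{k,n}>0$,
\[
\cE(\alpha,\alpha)\ge\sum_{k\ge0,\,n\ge2}b_{k,n}\Big\|\int\varphi(P)^{\otimes k}\otimes\varphi(Q)^{\otimes n}\,d\alpha\Big\|^2,
\]
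where $\alpha$ is viewed as a signed measure on paths. All these integrals vanish. Those with $n=0,1$ vanish too, because $\xi$ and $T\xi$ both merge to $\mu$. By Stone--Weierstrass, $(P,Q)$ has the same law under $\xi$ and $T\xi$.

Under $\xi$, either $Q=P$ or $Q$ is a point mass. Under $T\xi$, with positive probability, both incoming legs have nondegenerate conditional laws and exactly one of them is revealed. On this event $Q$ is not a point mass. The endpoints of its support are strictly monotone functions of the revealed field, so $Q\ne P$ with positive probability. This is a contradiction.
\end{proof}

\subsection{Even connectivity}

\begin{lemma}[Reflection positivity]\label{RP}
Let the number $n$ of legs be even.
\begin{enumerate}
\item[(a)] In zero field, $\hE[W\cos(\omega\sum_{i\le n}u_i)]\ge0$ for all $\omega\in\mathbb R$.
\item[(b)] If $n\ge4$, then $I''_{n,0}(p)\ge|I''_{n,B'}(p)|$ for all $B'\in\mathbb R$ and $p\in[0,1]$.
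\end{enumerate}
\end{lemma}

\begin{proof}
Divide the legs into two halves and flip the second half, which preserves its law. In the field $B_1-B_2$ the total field is then $Y-Y'$. Here $Y$ is $B_1$ plus the sum over the first half, and $Y'$ is $B_2$ plus the sum over the second half. We have
\[
\cosh(Y-Y')=\cosh Y\cosh Y'\,(1-\tanh Y\tanh Y').
\]
By (T2) and (T3), $W=W_{\log\cosh Y}\,W_{\log\cosh Y'}\,W_G$. The last factor is the kernel of Lemma~\ref{kernel} with $\vartheta=1$, evaluated on the tilted paths of $\tanh Y$ and $\tanh Y'$. So $W$ is a positive semidefinite kernel in the two halves, and so is $We^{i\omega Y}e^{-i\omega Y'}$. For $B_1=B_2=0$ the halves are independent with the same law, which proves (a).

For (b), place legs $1,2$ in the first half and legs $3,4$ in the second. Let $Q,Q'$ be the laws of $Y,Y'$ determined by the $Q_i$, and put $Z_0(Q)=\int\cosh^my\,Q(dy)$. By Lemma~\ref{kernel}, $Z=Z_0(Q)Z_0(Q')(1-X)$, where $X$ is a positive semidefinite kernel in $(Q,Q')$. By \eqref{series},
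\[
f=Z\log Z_0(Q)+Z\log Z_0(Q')+\big(Z-Z_0(Q)Z_0(Q')\big)+Z_0(Q)Z_0(Q')\sum_{k\ge2}\frac{X^k}{k(k-1)}.
\]
Each of the first three terms is linear in $Q$ or in $Q'$, so $D_1D_2D_3D_4$ annihilates it. The last term, multiplied by $W$, is a bounded positive semidefinite kernel. Formula \eqref{Ik} applies the same linear operation to each of its two arguments. Hence $(B_1,B_2)\mapsto I''_{n,B_1-B_2}(p)$ is positive semidefinite, and (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

\paragraph{Two tools for estimating differences.}
Let $Q_i^s=(1-s_i)P_i+s_i\delta_{u_i}$. The first derivative at $s_i=0$ of a smooth function $\Gamma$ has mean zero in $u_i$. Taylor's formula therefore gives
\begin{equation}\label{taylor}
D_1\cdots D_k\Gamma=\int\partial_{s_1}^2\cdots\partial_{s_k}^2\Gamma(Q^s)\prod_{i\le k}(1-s_i)\,ds_i\,P_i(du_i),\qquad s\in[0,1]^k.
\end{equation}
Put $a_i=|u_i-\bar u_i|+\sqrt{v_i}$, so that $\int a_i^2\,dP_i\le4v_i$. An integral $\int\chi(\sum z_i)\prod Q_i^s(dz_i)$ is affine in each $s_i$. For $S\subset\{1,\dots,k\}$, its derivative $\partial_S=\prod_{i\in S}\partial_{s_i}$ is bounded by $\|\chi^{(|S|)}\|_\infty\prod_{i\in S}a_i$. Consequently, if $\Gamma$ is a smooth function of finitely many such integrals, then
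\begin{equation}\label{smooth}
|D_1\cdots D_k\Gamma|\le Kv_1\cdots v_k,
\end{equation}
where $K$ depends only on bounds for the derivatives of the functions involved.

Next, let $L_i(\lambda)=\int e^{\lambda z}Q_i(dz)$. Let $\bar Z$ be a positive constant times $\prod_{i\le k}L_i(\lambda)$, and put $R=Z-\bar Z$. For $k\ge2$, the difference $D_1\cdots D_kf$ is unchanged if $f$ is replaced by
\begin{equation}\label{ftilde}
\tilde f=Z\log\frac Z{\bar Z}-Z+\bar Z=\frac{R^2}{\bar Z}\,\Lambda\Big(\frac R{\bar Z}\Big),\qquad\Lambda(z)=\frac{(1+z)\log(1+z)-z}{z^2}.
\end{equation}
Indeed, every term of $f-\tilde f$ is affine in at least one of $Q_1,\dots,Q_k$. The function $\Lambda$ is smooth on $(-1,\infty)$, with $\Lambda(0)=1/2$.

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Constants may depend on $c$ and $\beta$. First take $\bar Z=1$. The derivatives of $(\cosh^m-1)/m$ are bounded on compact sets, uniformly in $m$. We apply \eqref{smooth} to $\tilde f/m^2$ and to its derivative in the field, and use (T1) for $W$. This gives
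\begin{equation}\label{lip}
|I''_{c,B}(p)-I''_{c,0}(p)|\le K|B|\,m^2\Delta^4\qquad(|B|\le1).
\end{equation}

Now consider a large field $B'$, and put $\varepsilon=e^{-2B'}$. Then
\[
\cosh^m(B'+y)=2^{-m}e^{mB'}\big(e^{my}+m\varepsilon\,e^{(m-2)y}+m\varepsilon^2\chi(y)\big),
\]
where the derivatives of $\chi$ on $[-c\beta,c\beta]$ are bounded uniformly in $m$ and small $\varepsilon$. With $\bar Z=2^{-m}e^{mB'}\prod_{i\le c}L_i(m)$, formula \eqref{ftilde} becomes
\[
\tilde f=2^{-m}e^{mB'}m^2\varepsilon^2\Big(\frac12\prod_{i\le c}\frac{L_i(m-2)^2}{L_i(m)}+\varepsilon\,\Gamma\Big),
\]
where $\Gamma$ satisfies \eqref{smooth} uniformly. The difference $D_i[L_i(m-2)^2/L_i(m)]$ equals $\int e^{mz}dP_i$ times the variance of $e^{-2z}$ under the law proportional to $e^{mz}P_i(dz)$. It is therefore at least $v_i/K$. By (T1), $We^{mB'}$ is bounded below. Hence, for a fixed large $B'=B'(c,\beta)$, we have $I''_{c,B'}\ge m^2\Delta^4/K$ on $[0,1]$.

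Lemma~\ref{RP}(b) transfers this lower bound to $I''_{c,0}$. By \eqref{lip}, $I''>0$ when $|B|$ is small enough, contradicting Proposition~\ref{criterion}.
\end{proof}

\subsection{An expansion of the differences}

For a result uniform in $c$, the error terms must decay with the total field as fast as the main term does. The next lemma provides this.

\begin{lemma}\label{expansion}
Let $\beta\le1$ and $2\le k\le5$, and fix $Q_i$ for $i>k$. Put
\[
\psi(y)=\int\cosh^m\Big(y+\sum_{i>k}z_i\Big)\prod_{i>k}Q_i(dz_i),\qquad\gamma=(\log\psi)'',\qquad\rho_i=\int|u-\bar u_i|^3P_i(du).
\]
Then $0<\gamma\le2$ and $|\gamma^{(j)}|\le K_j\gamma$. With all functions evaluated at $y=B+\bar u_1+\dots+\bar u_k$,
\[
D_1\cdots D_kf=\frac12\,C_k\prod_{i\le k}v_i+O\Big(\psi\gamma^2\sum_{i\le k}\rho_i\prod_{j\le k,\,j\ne i}v_j\Big),
\]
where $|C_k|\le K\psi\gamma^2$ and
\[
C_2=\psi\gamma^2,\qquad C_4=\psi\,(\gamma''^2-12\gamma\gamma'^2+6\gamma^4).
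\]
All constants are absolute.
\end{lemma}

\begin{proof}
Let $g=\log\psi$ and $h=m\log\cosh$. Let $\langle\cdot\rangle$ be the average with weight $e^{h}$ in the integral defining $\psi$. Then $|g'|\le1$ and $\gamma=\langle h''\rangle+\Var(h')$. Each higher derivative of $g$ is a sum of joint cumulants of derivatives of $h$. Since $|h^{(j)}|\le K_jh''$ for $j\ge2$, a cumulant containing such a derivative is $O(\langle h''\rangle)$. A cumulant of $h'$ alone is $O(\Var h')$. This proves the bounds on $\gamma$.

Centre each $P_i$, $i\le k$, so that $u_i$ now stands for $u_i-\bar u_i$. In \eqref{ftilde} choose $\lambda=g'(y)$ and $\bar Z=\psi(y)\prod_{i\le k}L_i(\lambda)$. Then $R$ is the integral of
\[
\chi(z)=\psi(y)\,e^{\lambda z}\big(e^{g(y+z)-g(y)-\lambda z}-1\big).
\]
By the bounds on $\gamma$, the function $\chi$ and its derivatives are $O(\psi\gamma)$ for $|z|\le10$. Hence, for every $S\subset\{1,\dots,k\}$,
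\[
\partial_SR=\chi^{(|S|)}(0)\prod_{i\in S}u_i+O\Big(\psi\gamma\prod_{i\in S}a_i\sum_{i\le k}a_i\Big).
\]
The analogous formula holds for $\partial_S\bar Z$, without the factor $\gamma$.

The ratios $Z/\psi$ and $\bar Z/\psi$ are bounded above and below. The derivative $\partial_{s_1}^2\cdots\partial_{s_k}^2\tilde f/\psi$ is a sum of products of factors $\partial_SR/\psi$ and $\partial_S\bar Z/\psi$, with coefficients smooth in these ratios. In each product every index occurs exactly twice. By \eqref{ftilde}, at least two of the factors come from $R$, where $S=\emptyset$ is allowed. Replacing each factor by its leading value gives
\[
\partial_{s_1}^2\cdots\partial_{s_k}^2\tilde f=2^{k-1}C_k\prod_iu_i^2+O\Big(\psi\gamma^2\prod_ia_i^2\sum_ia_i\Big).
\]
Here $C_k=O(\psi\gamma^2)$ depends only on the derivatives of $\psi$ at $y$. The expansion follows from \eqref{taylor} and $\int a_i^3\,dP_i\le8\rho_i$.

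To identify $C_k$, take $P_i$ uniform on $\pm\sqrt{v_i}$ and send the $v_i$ to zero one at a time. On an expression $\Gamma[\psi](y)$, the operator $2D_i/v_i$ tends to
\[
\mathcal L\Gamma=\partial_y^2\Gamma-\frac d{ds}\Gamma[\psi+s\psi'']\Big|_{s=0}.
\]
So $2^{k-1}C_k=\mathcal L^k(\psi\log\psi)$. Direct differentiation gives $\mathcal L(\psi\log\psi)=\psi g'^2$ and $\mathcal L(\psi g'^2)=2\psi\gamma^2$. For a function $H(\gamma,\gamma')$ it gives
\[
\mathcal L(\psi H)=\psi\big(H_{11}\gamma'^2+2H_{12}\gamma'\gamma''+H_{22}\gamma''^2-2\gamma^2H_1-6\gamma\gamma'H_2\big),
\]
where subscripts denote partial derivatives. Thus $C_2=\psi\gamma^2$, $C_3=\psi(\gamma'^2-2\gamma^3)$, and $C_4$ is as stated.
\end{proof}

\subsection{Weak couplings and arbitrary connectivity}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
All constants here are absolute. We show that $I$ would have to be almost constant, and then that its curvature at $p=1$ is too large for this.

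\emph{Comparison with an even vertex.} Let $n\ge0$ be the even number among $c-4$ and $c-5$. Put
\[
\kappa(p)=\hE_p[W\psi(0)\gamma(0)^2],
\]
where $W$ and $\psi$ are built from the same $n$ legs, in zero field.

Inserting or deleting one leg, or shifting the field by $O(\beta_0)$, multiplies each of $W$, $\psi$ and $\gamma$ by $1+O(\beta_0)$. For $W$ this is (T1), and for $\psi$ it follows from $|(\log\psi)'|\le1$. For $\gamma$, inserting a leg $z$ gives the new value $\langle\gamma(y+z)\rangle+\Var((\log\psi)'(y+z))$, and we use $|\gamma'|\le K\gamma$ and $\gamma\le2$.

In Lemma~\ref{expansion} we have $\rho_i\le2\beta_0v_i$. A bounded number of the above changes reduces $W\psi\gamma^2$ to the expression in $\kappa$, which is independent of the legs $1,\dots,k$. Both $I$ and $\tilde I:=I_{n+4,0}$ therefore equal $(1+O(\beta_0))\Delta^2\kappa/2$. With $w=c\Delta$, formula \eqref{Ik} gives in the same way
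\begin{equation}\label{harnack}
|I'(p)|\le Kw\,I(p),\qquad|I'''(p)|\le Kw^3I(p).
\end{equation}

\emph{Flatness.} By Lemma~\ref{RP}(b), $\tilde I$ is convex. Let $M=\max\{\tilde I(0),\tilde I(1)\}$. Proposition~\ref{criterion} implies $\int_0^1(M-\tilde I)\le K\beta_0M$. The function $M-\tilde I$ is concave and nonnegative, so its maximum is at most twice its integral. Hence
\begin{equation}\label{flat}
I(p)=(1+O(\beta_0))\,I(1)\qquad(0\le p\le1).
\end{equation}

\emph{Curvature at $p=1$.} At $p=1$ the function $\psi$ is a translate of $\cosh^m$. So $C_4$ is a translate of
\begin{equation}\label{C}
C(y)=m^2\sech^{4-m}y\,\Big[16-48(1+m)\sech^2y+(36+48m+6m^2)\sech^4y\Big].
\end{equation}
Let $Y=u_1+\dots+u_n$. Then $\kappa(1)=m^2\hE[W\sech^{4-m}Y]$. Since $|C|+|C'|\le Km^2\sech^{4-m}$, the comparison above gives
\[
I''(1)=\tfrac12(c-2)(c-3)\,\Delta^4\Big(\hE[W\,C(Y)]+O(\beta_0)\,\kappa(1)\Big).
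\]
The appendix shows that $C-\frac1{14}m^2\sech^{4-m}$ has a nonnegative Fourier transform. By Lemma~\ref{RP}(a) and Fourier inversion, $\hE[WC(Y)]\ge\kappa(1)/14$. As $(c-2)(c-3)\ge c^2/8$, for small $\beta_0$ we obtain
\[
I''(1)\ge w^2I(1)/120 .
\]
By \eqref{harnack}, there is an absolute $\ell>0$ such that $I''(p)\ge w^2I(1)/240$ for all $p\in[0,1]$ with $p\ge1-\ell/w$.

If $w\le\ell$, then $I$ is strictly convex on $[0,1]$, contradicting Proposition~\ref{criterion}. If $w>\ell$, then
\[
I(1)-2I\Big(1-\frac\ell{2w}\Big)+I\Big(1-\frac\ell w\Big)\ge\frac{\ell^2}{960}\,I(1),
\]
which contradicts \eqref{flat} when $\beta_0$ is small enough.
\end{proof}

\subsection{The neighbourhood of the critical point}\label{critical}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Constants may depend on $c$. Since $\beta_c<1$, we may assume $\beta\le1$ and $|B|\le1$. Put $q=\E t^2$ and $\eta=\sqrt q+|B|$.

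\emph{The cavity fields are small.} Let $G=\log(1+\theta\tau_nt_{n+1})$, with its recursion computed under $\PP^{F^{(n)}}$. We have $1-\tau_{n+1}^2=(1-\tau_n^2)(1-\theta^2t_{n+1}^2)e^{-2G}$. By \eqref{add},
\[
\E^{F^{(n+1)}}[1-\tau_{n+1}^2]=\E^{F^{(n)}}\big[(1-\tau_n^2)(1-\theta^2t_{n+1}^2)\;W_G\,e^{(m-2)G}\big].
\]
The logarithm of $W_Ge^{(m-2)G}$ is a combination of $G_0,\dots,G_r$ with negative coefficients. By (T1),
\[
G_j\le\theta\,\E^{F^{(n)}}[\tau_n|\cF_j]\;\E[t_{n+1}|\cF_j].
\]
This upper bound is odd under the flip of leg $n+1$, while the weight $(1-\tau_n^2)(1-\theta^2t_{n+1}^2)$ is even. Jensen's inequality with respect to this weight gives
\[
\E^{F^{(n+1)}}[1-\tau_{n+1}^2]\ge(1-\theta^2q)\,\E^{F^{(n)}}[1-\tau_n^2].
\]
Since $T\mu=\mu$, it follows that
\[
1-q\ge(1-\theta^2q)^{c-1}\sech^2B .
\]
At $(\beta,B)=(\beta_c,0)$ the only solution in $[0,1]$ is $q=0$. By compactness, $\eta\to0$ as $\varepsilon_c\to0$, uniformly over terminal pairs.

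\emph{The last step is carried by small fields.} Let $t'$ be a second, independent draw from $A_{r-1}$. Put
\[
d_2=\E(t-t')^2,\qquad d_3=\E\big[(t-t')^2(|t|+|t'|)\big].
\]
Write $F=F^{(c-1)}$ and $\tau=\tau_{c-1}$, and let $F',\tau'$ be the same functions of the $t_i'$. Since $T\mu=\mu$,
\begin{equation}\label{d3}
d_3=\E\big[\mathcal D\,(\tau-\tau')^2(|\tau|+|\tau'|)\big],\qquad\mathcal D=W_F\,e^{m(F+F'-F_{r-1})}.
\end{equation}
Define
\[
s_j=|t_j|+|t_j'|+\E\big[|t_j|\,\big|\,\cF_{r-1}\big]+\sum_{k<r}(x_{k+1}-x_k)\,\E\big[|t_j|\,\big|\,\cF_k\big],\qquad S_i=|B|+\sum_{j\ne i}s_j .
\]
The variable $s_j\le4$ depends only on leg $j$, and $\E s_j^2\le16q$. If $B=0$ and $t_j=0$ for all $j\ne i$, then $F=0$ and $\tau=\theta t_i$. By smoothness and (T1), for every $i$,
\[
\mathcal D=1+O(S_i),\qquad\tau=\theta t_i+O(S_i),\qquad\tau'=\theta t_i'+O(S_i).
\]
Changing one variable at a time, we also have $\tau-\tau'=\sum_i(t_i-t_i')(\theta+O(S_i))$.

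Expand the square in \eqref{d3}. Since $S_i$ is independent of leg $i$, each diagonal term is at most $\theta^3d_3+K\eta d_2$. A term with $i\ne j$ is at most
\[
K\,\E\Big[|t_i-t_i'|\,|t_j-t_j'|\Big(|B|+\sum_ls_l\Big)\Big]\le K\eta\,d_2,
\]
by Cauchy--Schwarz and independence. Thus $d_3\le(c-1)\theta^3d_3+K\eta d_2$. At $\beta_c$ we have $(c-1)\theta^3=\theta<1$. For small $\varepsilon_c$ we conclude that $d_3\le K\eta d_2$.

The tilt defining $\hE$ and $P_i$ has densities bounded above and below, and $t\mapsto u$ is odd and bi-Lipschitz. So $d_2\le K\Delta$. By Jensen's inequality, $\rho_i+v_i|\bar u_i|\le3\iint(u-u')^2(|u|+|u'|)\,dP_i\,dP_i$. Hence
\begin{equation}\label{third}
\hE\big[\rho_i+v_i|\bar u_i|\big]\le Kd_3\le K\eta\Delta .
\end{equation}

\emph{Convexity.} For $\psi=\cosh^m$ and $y=0$ we have $C_4=4m^2+6m^4$. In general, $C_4/\psi$ is a polynomial in the ratios $\psi^{(j)}/\psi$, $j\ge1$, with no terms of degree less than two. All derivatives of $\cosh^m$ of positive order are $O(m)$ on compact sets. Therefore
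\[
C_4\ge m^2\Big(4-K|B|-K\sum_{i\le4}|\bar u_i|-K\sum_{i>4}\int|z|\,Q_i(dz)\Big).
\]
By (T1), $1/K\le W\le K$. Lemma~\ref{expansion}, \eqref{third} and the independence of the legs now give
\[
I''(p)\ge m^2\Delta^4\,(1/K-K\eta)\qquad(0\le p\le1).
\]
This is positive for small $\varepsilon_c$, contradicting Proposition~\ref{criterion}.
\end{proof}

\subsection{Instability of the replica symmetric solution}

\begin{lemma}\label{RS}
If $c\ge3$, $B=0$ and $\beta>\beta_c$, then $\Phi_1<\Phi_0$.
\end{lemma}

\begin{proof}
Let $\mu$ be a minimizer for $r=0$. The value at the uniform measure on $\pm a$, minus the value at $\delta_0$, is
\[
-\tfrac c4\,\theta^2\big((c-1)\theta^2-1\big)a^4+O(a^6).
\]
So $\mu\ne\delta_0$. By Lemma~\ref{fixed}, $\tau_{c-1}$ has law $\mu$.

Consider the Hoeffding decomposition of $F^{(c)}$ in the independent variables $t_i$. Let $\sigma_k^2$ be the squared norm of one component of order $k$. By \eqref{add}, the components that involve $t_c$ are those of $\log(1+\theta\tau_{c-1}t_c)$. Hence
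\[
\Var F^{(c)}=\sum_{k\ge1}\binom ck\sigma_k^2,\qquad\Var F^{(\mathrm e)}=2\sigma_1^2+\sum_{k\ge2}\binom{c-1}{k-1}\sigma_k^2 .
\]
The one-step order parameter $\delta_\mu$ has value $\Phi_0$ at $x_1=0$. Its derivative in $x_1$ there is
\[
\frac12\Big(\Var F^{(c)}-\frac c2\Var F^{(\mathrm e)}\Big)=-\frac14\sum_{k\ge3}(k-2)\binom ck\sigma_k^2 .
\]
It remains to show that some $\sigma_k$ with $k\ge3$ is nonzero.

Otherwise, all third mixed differences of $\log\cosh(\sum u_i)$ would vanish on the support. A third difference of $\log\cosh$ with equal positive steps, centred at $y>0$, is strictly negative. Indeed, it is the convolution of $(\log\cosh)'''$, which is odd and negative on $(0,\infty)$, with an even unimodal kernel.

Let $a>0$ belong to the support of $u$. If $c\ge4$, let three legs vary in $\{-a,a\}$ and fix the others at $a$. The centre is $(c-3)a>0$. If $c=3$, the self-consistency equation puts $0$ in the support, because $\tanh(a-a)=0$. Let the three legs vary in $\{0,a\}$. The centre is $3a/2>0$. In both cases the difference is nonzero.
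\end{proof}

\begin{proof}[Proof of Theorem~\ref{full}]
Take $\beta_1(c)=\infty$ if $c$ is even or $c=3$, and $\beta_1(c)=\max\{\beta_0,\beta_c+\varepsilon_c\}$ otherwise. By (T1), each $\Phi_r$ is $1$-Lipschitz in $B$. Lemma~\ref{RS} therefore gives $\Phi_r\le\Phi_1<\Phi_0$ for all $r\ge1$ and small $|B|$. Now apply Theorem~\ref{main} and \eqref{upper}.
\end{proof}

\section{Summary and conclusion}

For every connectivity $c\ge3$, the $\pm J$ spin glass on a random regular graph has an open region of temperatures and fields in which each further step of replica symmetry breaking strictly improves the M\'ezard--Parisi bound. In this region no finite-step solution gives the free energy, which answers there the question left open in \cite{Con2}. The passage to infinitely many steps proposed in \cite{Con1} is thus necessary. This conclusion uses only the upper bound \eqref{upper}, and does not assume that $\Phi_\infty$ is exact.

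Two questions are not settled here. For odd $c\ge5$, the proof does not reach $\beta\ge\beta_1(c)$, where the unpaired leg is no longer a small perturbation of an even vertex. Also, we show that the hierarchy has infinitely many levels, but not that they fill an interval.

\appendix
\section{A Fourier inequality}

We show that, for $0<m\le1$ and $C$ as in \eqref{C}, the function $C-\frac1{14}m^2\sech^{4-m}$ has a nonnegative Fourier transform. The transform of $\sech^\nu$ is
\[
S_\nu(\omega)=\frac{2^{\nu-1}}{\Gamma(\nu)}\,\Big|\Gamma\Big(\frac{\nu+i\omega}2\Big)\Big|^2>0,\qquad\text{and}\qquad S_{\nu+2}=\frac{\nu^2+\omega^2}{\nu(\nu+1)}\,S_\nu .
\]
With $\nu=4-m$ and $z=1-m$, the transform of $C$ is therefore
\[
m^2S_\nu(\omega)\;\frac{b_2\,\omega^4+b_1\,\omega^2+\nu(\nu+2)\,b_0}{\nu(\nu+1)(\nu+2)(\nu+3)},
\]
where
\begin{align*}
b_2&=36+48m+6m^2,\\
b_1&=-144+384m-72m^3+12m^4,\\
b_0&=6-20z+52z^2+36z^3+6z^4 .
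\end{align*}
The denominator is at most $840$, so it suffices to show that the numerator is at least $60$.

If $m\ge1/2$, then $b_1\ge-144+312m>0$, $b_0\ge6-100/52>4$ and $\nu(\nu+2)\ge15$. The numerator exceeds $60$.

If $m\le1/2$, then $b_2\omega^4+b_1\omega^2\ge36\omega^4-144\omega^2\ge-144$, while $b_0\ge13$ and $\nu(\nu+2)\ge19$. The numerator is at least $103$.

\end{document}
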